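\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{prob}{Problem}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\Ric{\operatorname{Ric}}
\newcommand\Rm{\operatorname{Rm}}
\newcommand\tr{\operatorname{tr}}
\newcommand\dv{\operatorname{div}}
\newcommand\Lie{\mathcal L}
\newcommand\Ro{\mathring R}
\newcommand\sR{\mathsf R}
\newcommand\sd{\mathsf d}
\newcommand\cW{\mathcal W}
\newcommand\AH{\mathrm{AH}}
\newcommand\pa{\partial}
\newcommand\ep{\varepsilon}

\title[Einstein four-manifolds without Killing fields]
{Positive Einstein four-manifolds with generic holonomy and no Killing fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Einstein metrics of positive scalar curvature, with holonomy $SO(4)$ and with
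no Killing fields even locally, are constructed on infinitely many closed
simply connected four-manifolds. The metrics are collapsed, and their curvature
concentrates on copies of two Ricci-flat manifolds with fibred boundary, the
Riemannian Schwarzschild space and the Atiyah--Hitchin manifold. The linearized
equation is inverted by separating off the modes which are constant on the
fibres and analyzing the model operators which remain. This reduces the
dimension of the problem as a symmetry would, although there is no symmetry.
\end{abstract}

\maketitle

\section*{Introduction}

Closed Einstein manifolds of positive scalar curvature have been found by making
the equation smaller. Either the holonomy is reduced, as for K\"ahler metrics,
or the metric is taken to be invariant under a group of positive dimension. In
dimension four the simply connected examples were for a long time the round
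sphere, the K\"ahler--Einstein metrics on del Pezzo surfaces \cite{Tian}, and
the two toric metrics of Page \cite{Page} and of Chen, LeBrun and Weber
\cite{CLW}; see \cite{Anderson1}, \cite{LeBrun}. The list has recently become
infinite. Ozuch \cite{Ozuch} and Broder and Lafuente \cite{BL} found Einstein
metrics on all connected sums of copies of $S^2\times S^2$, and Ozuch also on an
infinite non-spin family. Li and Sun \cite{LS} studied compact toric Einstein
four-manifolds in general, and Chu and Stern \cite{CS} gave a variational
construction on connected sums of $S^2\times S^2$. As far as we know, every
simply connected example obtained so far is K\"ahler or has a Killing field.

This leaves the question whether a positive Einstein four-manifold must have
one of these two structures. The purpose of this paper is to show that it need
have neither.

\begin{theorem}\label{main}
For every sufficiently large $n$ divisible by $4$ there is a closed smooth
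four-manifold $M$, homeomorphic to the connected sum of $n$ copies of
$S^2\times S^2$, with a metric $\tilde g$ such that $\Ric(\tilde g)=3\tilde g$,
the holonomy group of $\tilde g$ is $SO(4)$, and no open subset of $M$ carries a
non-zero Killing field. The volume of $\tilde g$ is comparable to $n^{-3}$.
\end{theorem}

Our substitute for symmetry has a parallel in the work of Mazzeo and Melrose on
manifolds with fibred boundary \cite{MM}. There, an operator built from vector
fields tangent to the fibres is controlled by its symbol and by a normal
operator, a family of operators on the fibres. For an operator of Laplace type
and flat fibres, this family fails to be invertible only on the modes constant
along the fibres. So short fibres reduce a problem to the base, whether or not
they are the orbits of a group of isometries. We make a similar reduction for a
collapsing family of metrics, where the non-constant modes
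are controlled by a Poincar\'e inequality. Three model operators are
left, and the linearized Einstein operator is uniformly invertible, after a
finite rank correction, because their null spaces can be computed.

The geometry is as follows. We start from a metric on $S^3\times S^1$ which is
Einstein except for a crease over the Clifford torus, which we call the wall.
The circle has length of order $n^{-2}$. The crease is replaced by a square
lattice of $n^2$ small Schwarzschild spaces. At this stage the circle still acts
isometrically. We then divide by a dihedral group which reverses the circle. Its
fixed points lie over one of the two core circles of $S^3$, and in the quotient
we replace them by two Atiyah--Hitchin manifolds of opposite orientation. The
result is simply connected, and the circle direction has no global orientation.
This rules out two of the three Killing fields of the starting metric, and the
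lattice rules out the third.

Several ingredients are borrowed. The use of Atiyah--Hitchin manifolds at the
fixed points of an involution of a collapsed circle bundle is due to Foscolo
\cite{Foscolo}, who worked with hyperk\"ahler metrics on the K3 surface. The
lattice is modelled on the doubling of the Clifford torus by Kapouleas and Yang
\cite{KY}, and surgery on the fibres of $S^3\times S^1$ goes back, for positive
Ricci curvature, to Sha and Yang \cite{SY}. The two halves of the starting
metric are positive analogues of the Dehn fillings of \cite{Anderson2}. The
effect of the lattice on the linearized equation is computed as in the
homogenization theory of Cioranescu and Murat \cite{CM}.

The topology in Theorem~\ref{main} grows with $n$, and the method does not
decide the following.

\begin{prob}
Does some fixed closed four-manifold carry infinitely many positive Einstein
metrics with holonomy $SO(4)$ and no local Killing fields?
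\end{prob}

The model operators are treated in \S\ref{S1} and \S\ref{S2}. An approximate
solution is built in \S\ref{S3}, the linear theory occupies \S\ref{S4} and
\S\ref{S5}, the equation is solved in \S\ref{S6}, and Killing fields are
excluded in \S\ref{S7}.

\section{The limiting metric}\label{S1}

We write $\Delta=\tr\nabla^2$ and $(\Ro h)_{ab}=R_{acbd}h^{cd}$, with the sign
for which $\Ro g=\Ric$. On symmetric two-tensors set
\[
Ph=\nabla^*\nabla h-2\Ro h,\qquad Bh=\dv h-\tfrac12 d\tr h .
\]
Then $B(\Lie_Xg)=\Delta X+\Ric(X)$, and if $\Ric=\Lambda g$ the linearization of
the Ricci tensor satisfies
\begin{equation}\label{lin}
2(\Ric'(h)-\Lambda h)=Ph+\Lie_{Bh}\,g .
\end{equation}

Let $t=\sqrt{3/5}$ and $T(s)=\tan(3s/2)$, and define $s_0\in(0,\pi/6)$ by
$T(s_0)=t$. Define $a$ and $b$ on $[0,s_0]$ by
\[
a'/a=\tfrac3{2T}+\tfrac T2,\qquad b'/b=-T,\qquad a(s_0)=b(s_0)=1,
\]
and put $\ell=2\pi/a'(0)$. The product $w=ab^2$ is a multiple of $\sin3s$. For
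$y,y'\in\RR/\ell\ZZ$ the metric $ds^2+a^2dy^2+b^2(dy'^2+d\tau^2)$ is smooth on
the product of a solid torus with the $\tau$-line. It satisfies $\Ric=3$, since
$(wa'/a)'=(wb'/b)'=-3w$ and $2a'b'/ab+(b'/b)^2=-3$. We call it a \emph{cap}. At
$s=s_0$,
\begin{equation}\label{values}
a'/a=3t,\quad b'/b=-t,\quad (a'/a)'=-8t^2,\quad (b'/b)'=-4t^2 .
\end{equation}

Glue two caps along $s=s_0$, exchanging $y$ and $y'$. With
$z=\pm\int_s^{s_0}b\,ds$ on the two caps this gives a Lipschitz metric on
$S^3\times\RR$,
\[
g_0=u^{-2}dz^2+A_1^2dx_1^2+A_2^2dx_2^2+u^2d\tau^2,
\]
where $(A_1,A_2,u)$ equals $(a,b,b)$ for $z>0$ and $(b,a,b)$ for $z<0$. The
$x_1$-circle collapses on the core $C_+$ of the cap $z>0$, and the $x_2$-circle
on the other core $C_-$. Let $e$ be the Euclidean metric in these coordinates
and $\sd=dz^2+dx_1^2+dx_2^2-d\tau^2$. By \eqref{values}, near the wall $z=0$,
\begin{equation}\label{crease}
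g_0=e-2t|z|\,\sd-4tz(dx_1^2-dx_2^2)+R_0,\qquad R_0=O(z^2),
\end{equation}
with $R_0$ smooth on each side. Fix a small $z_0>0$ and put $\cW=\{|z|\le z_0\}$.

For a diagonal metric, components of tensors will always refer to the
orthonormal frame $e_z,e_1,e_2,e_\tau$ of normalized coordinate fields. Call a
tensor \emph{homogeneous} if it is invariant under all translations in
$(x_1,x_2,\tau)$ and under the maps to $(\pm x_1,-x_2,-\tau)$. A homogeneous
vector field is a multiple of $e_z$. A homogeneous symmetric two-tensor has
components $h_{zz},h_{11},h_{22},h_{\tau\tau},h_{2\tau}$. Integrals of
homogeneous quantities are taken per unit of $\tau$. Fix a smooth homogeneous
vector field $Z\ne0$ which is a non-negative multiple of $e_z$ and vanishes near
$\cW$ and near both cores.

\begin{lemma}\label{vector}
On a cap, the smooth homogeneous solutions of $\Delta W+3W=0$ are the multiples
of one field $f'(s)\pa_s$, and $f'<0$ on $(0,s_0]$. Consequently a homogeneous
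solution on both caps which is continuous across the wall and satisfies
$\int\langle W,Z\rangle=0$ vanishes.
\end{lemma}

\begin{proof}
Write $W=\nabla f$. After adding a constant to $f$, the equation is
$\Delta f+6f=0$. Take $f(0)=1$. Since $\Delta\cos3s=-18\cos3s$, Sturm comparison
gives $f>0$ on $[0,s_0]$, and then $(wf')'=-6wf<0$. If $W$ is continuous, its
$z$-component is therefore zero or has the same strict sign on both caps, away
from the cores.
\end{proof}

Write $[f']=\pa_zf(0+)-\pa_zf(0-)$. In \S\ref{S5} the lattice will be shown to
impose the transmission conditions
\begin{equation}\label{jump}
\begin{gathered}{}
[h_{zz}']=[h_{\tau\tau}']=-[h_{11}']=-[h_{22}']
=2t(h_{zz}+h_{\tau\tau}-h_{11}-h_{22}),\\
[h_{2\tau}']=4t\,h_{2\tau}.
\end{gathered}
\end{equation}

\begin{prop}\label{macro}
Let $h$ be homogeneous and smooth on each closed cap, with components which are
continuous across the wall and satisfy \eqref{jump}. If $Ph=c\Lie_Zg_0$ on both
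caps and $\int\langle Bh+cZ,Z\rangle=0$, then $h=0$ and $c=0$.
\end{prop}

\begin{proof}
Put $W=Bh+cZ$. By \eqref{lin} and the Bianchi identity, $\Delta W+3W=0$ on both
caps. At the wall $(\dv h)_z=h_{zz}'+\sum k_a(h_{zz}-h_{aa})$, where
$k_1,k_2,k_\tau$ are the logarithmic derivatives of $A_1,A_2,u$. These jump by
$-2t,-2t,2t$. So \eqref{jump} shows that $\dv h$ and $d\tr h$ are continuous.
Lemma~\ref{vector} gives $W=0$, and hence $\Ric'(h)=3h$.

On a cap put $\xi=\int_0^sh_{ss}$ and $X=\frac12\xi\pa_s$. Then $h-\Lie_Xg_0$
has no $ds^2$ term. Let $\eta_a$ be its diagonal components. Linearizing
$w''=-9w$ shows that $\sum\eta_a$ is constant, and then linearizing the
equations for the three warping functions gives $(w\eta_a')'=0$. By smoothness
at the core each $\eta_a$ is constant and $\eta_y=0$. Thus
\[
h_{ss}=\xi',\quad h_{yy}=\xi a'/a,\quad h_{y'y'}=\eta+\xi b'/b,\quad
h_{\tau\tau}=\eta^*+\xi b'/b ,
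\]
with constants $\eta,\eta^*$. Similarly $h_{2\tau}=\omega A_2/u$ with
$(wA_2^2u^{-2}\omega')'=0$, so $\omega$ is constant on each cap. By continuity
the two constants agree. Since $[(A_2/u)']=-4t$, the last condition in
\eqref{jump} gives $\omega=0$.

Let $\xi_\pm$ be the values of $\xi$ at the wall on the two caps, and let
$p=h_{zz}(0)$, the common value of $\xi'$. From \eqref{values},
\begin{gather*}
[h_{\tau\tau}']=4t^2(\xi_++\xi_-)+2tp,\\
[h_{11}']=8t^2\xi_++4t^2\xi_--2tp,\qquad
[h_{22}']=4t^2\xi_++8t^2\xi_--2tp .
\end{gather*}
So \eqref{jump} gives $3\xi_++2\xi_-=2\xi_++3\xi_-=0$, that is $\xi_\pm=0$.
Continuity now forces $\eta=0$ on both caps and makes the two values of $\eta^*$
equal. The condition on $[h'_{\tau\tau}]$ reads $2tp=2t(p+\eta^*)$, so
$\eta^*=0$.

Hence $h=\Lie_Xg_0$, where $X$ vanishes on the wall and $\Delta X+3X=-cZ$. Pair
this equation with $Y=|f'|e_z$, with $f$ as in Lemma~\ref{vector}. The boundary
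terms from the two caps are $\pm\frac12\ell^2pf'(s_0)$ and cancel. So
$c\int\langle Z,Y\rangle=0$ and $c=0$. Lemma~\ref{vector} then gives $X=0$.
\end{proof}

\section{Two fibred ends}\label{S2}

The other two models are complete Ricci-flat manifolds which are asymptotic to
fibred cusp metrics in the sense of \cite{MM}, with circle fibres and with $1/r$
as boundary defining function.

The Schwarzschild metric of mass $m$ on $S=\RR^2\times S^2$ is
\[
g_S=\Big(\frac{1-m/2r}{1+m/2r}\Big)^2d\tau^2+\Big(1+\frac m{2r}\Big)^4
\sum_{i=1}^3dx_i^2=e+\frac{2m}r\sd+O\Big(\frac{m^2}{r^2}\Big),
\]
where $x_3=z$, $r=|x|\ge m/2$ and $\tau\in\RR/8\pi m\ZZ$. The sphere $r=m/2$ is
the \emph{bolt}. The functions $\zeta_i=(1+m^2/4r^2)x_i$ are harmonic, so
$P\nabla^2\zeta_i=0$. Moreover $\nabla^2\zeta_i=O(r^{-2})$.

Latin indices will run over the three directions other than $\tau$. For a
constant symmetric array $H$ put $\lambda=H_{\tau\tau}-\sum H_{ii}$. For a
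symmetric $3\times3$ matrix $N$ define
\begin{gather*}
(\sR[N]H)_{\tau\tau}=N_{ij}H_{ij},\qquad(\sR[N]H)_{\tau i}=-N_{ij}H_{\tau j},\\
(\sR[N]H)_{ij}=\lambda N_{ij}-\delta_{ij}N_{kl}H_{kl}+N_{ik}H_{kj}+N_{jk}H_{ki}.
\end{gather*}
To first order in a function $\phi(x)$, the operator $\Ro$ of the metric
$e+2\phi\sd$ is $\sR[\pa^2\phi]$. Finally define $C(H)$ by
\[
C_{ij}=\lambda\delta_{ij},\qquad C_{\tau\tau}=-\lambda,\qquad
C_{\tau i}=-2H_{\tau i}.
\]

\begin{lemma}\label{schw}
Let $m=1$. Suppose that $Ph=0$ on $S$ and
$\int|\nabla h|^2+r^{-2}|h-H|^2<\infty$ for a constant array $H$. Then $h$ is
independent of $\tau$, and
\begin{equation}\label{expansion}
h=H-\sR[\pa^2r]H+C(H)/r+O(r^{-3/2}),
\end{equation}
with the corresponding bounds on derivatives. If $H=0$, then $h$ is a linear
combination of the $\nabla^2\zeta_i$.
\end{lemma}

\begin{proof}
\emph{The non-constant modes.} In this paragraph rescale so that $2m=1$. Let $y$
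be the reciprocal of the area radius, so that $u^2=|\pa_\tau|^2=1-y$. Split
$g_S=g_1+g_2$ along $\RR^2$ and $S^2$. This splitting is parallel in the $\RR^2$
directions. Write $h=f(g_1-g_2)+h^\perp$, orthogonally. The operator $2\Ro$
equals $4y^3$ on $g_1-g_2$ and is at most $y^3$ on its complement. A calculation
gives
\[
-\Delta y=y^3\cdot y,\qquad
\Big(-\Delta+\frac1{4u^2}-4y^3\Big)(uy^{3/2})=\tfrac14(1-y)(1+2y)\,uy^{3/2}.
\]
These two positive functions give Hardy inequalities along the radial rays. If
$f$ has mean zero on each $\tau$-circle, the Poincar\'e inequality on the circle
supplies the term $f^2/4u^2$, and so
\begin{equation}\label{positive}
\int|\nabla h|^2-2\langle\Ro h,h\rangle\ge
\int|\nabla_{e_\tau}h^\perp|^2+(1-y)(1+2y)f^2 .
\end{equation}
Apply this to $h$ minus its $\tau$-average. If $H=0$, apply it also to the part
of the average which is odd under $\tau\mapsto-\tau$. Each of these solves the
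equation and has $\int r^{-2}|\cdot|^2<\infty$, so the left side vanishes. Each
is therefore parallel along the $\tau$-circles. The holonomy of such a circle is
the rotation of the $\RR^2$ directions through $2\pi y^2$. So these tensors are
invariant under all such rotations, hence are even and independent of $\tau$,
hence vanish.

\emph{The expansion.} Interior estimates give $h-H=O(r^{-1/2})$, with
derivatives. Put $\phi=1/r$. To first order in $\phi$, the connection forms of
the frame have zero divergence. So the Euclidean Laplacian of the components of
$h$ is $-2\sR[\pa^2\phi]H+O(r^{-7/2})$. This gives \eqref{expansion} with some
constant array $C$ in place of $C(H)$. The trace of $h$ is harmonic and has a
limit, so it is constant. The one-form $\dv h$ is harmonic and decays, so it
vanishes. Up to $O(r^{-5/2})$,
\[
(\dv h)_i=\pa_jh_{ij}+2H_{ij}\phi_j+\lambda\phi_i,\qquad
(\dv h)_\tau=\pa_jh_{\tau j}.
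\]
On inserting the expansion these become $(C_{ij}-\lambda\delta_{ij})\phi_j$ and
$(C_{\tau j}+2H_{\tau j})\phi_j$. The $\phi$ term in the trace is
$(\tr C-2\lambda)\phi$. Thus $C=C(H)$.

\emph{The null space.} Let $H=0$. Then $h=O(r^{-3/2})$ is a static solution of
$\Ric'(h)=0$. We linearize an identity of the kind used by Robinson
\cite{Robinson}. For a static metric $e^{2U}d\tau^2+e^{-2U}\gamma$ the vacuum
equations are $\Ric_\gamma=2dU^2$ and $\Delta_\gamma U=0$. Let $\nu$ be the unit
normal, and $\mathring A$ the trace-free second fundamental form, of the level
sets of $U$ with respect to $\gamma$. With $u=e^U$ put
\[
F=\log\frac{|dU|_\gamma}{\sinh^2U}=\log\frac{4|\nabla u|}{(1-u^2)^2}.
\]
Bochner's formula gives
\[
\Delta_\gamma F+2\coth U\,\langle dU,dF\rangle_\gamma+\tfrac12(\pa_\nu F)^2
=|\mathring A|^2 .
\]
For $g_S$ both $F$ and $\mathring A$ vanish. So the variation $\dot F$ in the
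direction $h$ solves a homogeneous elliptic equation without a term of order
zero. It is $O(r^{-1/2})$ at infinity. It vanishes on the bolt, where
$|\nabla u|=1/4$ for every smooth invariant metric. By the maximum principle
$\dot F=0$.

Subtract from $h$ the Lie derivative of $g_S$ along
$\frac12h_{\tau\tau}u\nabla u/|\nabla u|^2$. This makes $\dot u=0$. Then remove
the mixed radial and spherical components by a vector field tangent to the
spheres, obtained by radial integration from infinity. The sum $X$ of the two
fields is smooth, has no $\tau$-component, and is $O(r^{1/2})$. For
$h-\Lie_Xg_S$ the equation $\dot F=0$ says that $|dU|_\gamma$ is unchanged to
first order. Hence so is the mean curvature $-\pa_\nu\log|dU|_\gamma$ of the
level sets. By the Codazzi equation, the variation of $\mathring A$ is then
trace-free and divergence-free on $S^2$, and so is zero. Therefore the relative
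variation of the induced metric on the spheres does not depend on $r$. It is
$O(r^{-1/2})$, so it vanishes, and $h=\Lie_Xg_S$.

Finally $\Delta X=Bh=0$. The components of $X$ have Euclidean Laplacian
$O(r^{-5/2})$, so they have limits $c_i$ at infinity. The maximum principle
gives $X=\sum c_i\nabla\zeta_i$.
\end{proof}

For the Atiyah--Hitchin manifold $\AH$ we use the following facts, for which see
\cite{AH}, \cite{GM} and the summary in \cite{Foscolo}. It is complete and
hyperk\"ahler, $SO(3)$ acts on it isometrically, and it retracts onto
$\RR P^2$. Its end is the quotient of a circle bundle of degree $4$, over the
complement of a ball in $\RR^3$, by an involution which covers $-I$ and reverses
the fibres. The fibre generates $\pi_1(\AH)=\ZZ_2$. On the end the metric is
$V|dx|^2+V^{-1}\theta^2$ up to terms which decay exponentially with all
derivatives, where $V=1-c/r$ and $\theta$ is a constant multiple of the
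$SO(3)$-invariant connection form. Lastly, $\AH$ carries no non-zero $L^2$
harmonic two-form: on its double cover such forms are the multiples of Sen's
form, which is odd under the covering involution \cite{Hitchin}, \cite{HHM}.

\begin{lemma}\label{ah}
If $Ph=0$ on $\AH$ and $\int|\nabla h|^2+(1+r)^{-2}|h|^2<\infty$, then $h=0$.
\end{lemma}

\begin{proof}
The hypothesis allows integration by parts. The trace is harmonic and so
vanishes. Trace-free tensors are sections of $\Lambda^+\otimes\Lambda^-$, and
$\Lambda^+$ has a parallel frame. In this frame $P$ is three copies of the Hodge
Laplacian on $\Lambda^-$. So the components of $h$ are closed anti-self-dual
forms $\omega$, and it suffices to show that they are in $L^2$.

The part of $\omega$ with mean zero on the fibres is in $L^2$ by the Poincar\'e
inequality. The fibre average is $O(r^{-1/2})$ and has Euclidean Laplacian
$O(r^{-7/2})$. So it equals $\omega_0/r+O(r^{-3/2})$ with $\omega_0$ constant
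and anti-self-dual. The equation $d\omega=0$ forces $\omega_0=0$. The Laplacian
is then $O(r^{-9/2})$, and the average is $O(r^{-2})$.
\end{proof}

\section{The approximate metric}\label{S3}

Let $n$ be large and divisible by $4$. Put
\[
\ep=\frac{\ell}{10n},\qquad m=\frac{50t}{\pi}\ep^2,\qquad\beta=8\pi m,\qquad
L=\log\frac1\ep,
\]
so that $4\pi mn^2=2t\ell^2$. From now on $\tau\in\RR/\beta\ZZ$. Constants
implied by $O$ and $\lesssim$ do not depend on $n$. Let $\chi\ge0$ be a smooth
function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

Consider the isometries of $g_0$ which fix $z$ and send $(x_1,x_2,\tau)$ to
\begin{align*}
\alpha&:\ (x_1+10\ep,\,x_2,\,\tau),&
\gamma&:\ (x_1,\,x_2+20\ep,\,\tau+2\beta/n),\\
\iota&:\ (x_1+\ell/2,\,-x_2,\,-\tau),&
\kappa&:\ (-x_1,\,10\ep-x_2,\,\beta/n-\tau).
\end{align*}
They generate a finite group $\widehat G$. The subgroup $D=\langle
\gamma,\iota\rangle$ is dihedral of order $n$. It is normal, since
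$\kappa\gamma\kappa=\gamma^{-1}$ and $\kappa\iota\kappa=\gamma\iota$. The
non-trivial powers of $\gamma$ act freely on $S^3\times S^1$. The other
non-trivial elements of $D$ have fixed points only over the $n$ points
$q_i\in C_+$ with $x_2=10\ep i$. These form two $D$-orbits, which are exchanged
by $\kappa$. The lattice
\[
\Gamma=\{z=0,\ x_1\in10\ep\ZZ,\ x_2\in5\ep+10\ep\ZZ\}
\]
has $n^2$ points. It is a single $\widehat G$-orbit, $D$ acts on it freely, and
$\kappa$ fixes its point $p_0=(0,5\ep)$. We now modify $g_0$ equivariantly near
the wall and near $C_+$.

On $\cW$ let $r$ be the Euclidean distance to $\Gamma$. Let $\phi$ be the
solution of $-\Delta_e\phi=4\pi m\sum_{p\in\Gamma}\delta_p$ of the form
$\phi=-t|z|+\phi^\perp$, where $\phi^\perp$ has mean zero on each torus
$z=\text{const}$. It is $\ep$ times a fixed function of $(x_1,x_2,z)/\ep$, and
$\phi^\perp$ decays exponentially in $|z|/\ep$. With $R_0$ as in \eqref{crease},
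put
\[
g=g_0-\chi(|z|/\ep)R_0+2\chi(2|z|/z_0)\phi^\perp\sd\qquad\text{for }r\ge2\ep .
\]
For $0<r\le2\ep$ the same expression has the form $e+(2m/r)\sd+v$, where $v$ is
smooth and $\pa^jv=O(\ep^{1-j})$. There we insert a copy of $S$, setting
\[
g=e+\frac{2m}r\sd+\chi(r/\ep)\Big(g_S-e-\frac{2m}r\sd\Big)
+\big(1-\chi(r/2m)\big)v .
\]
This metric is diagonal, and it equals $g_S$ for $r\le2m$.

Near $C_+$ put $\vartheta=2\pi x_1/\ell$ and $b_0=b(0)>1$. Then
$g_0=e_++O(s^2)$, where $e_+=ds^2+s^2d\vartheta^2+b_0^2(dx_2^2+d\tau^2)$. Here
let $r$ be the $e_+$-distance to the points $q_i$. Choose a fixed function $F$
of $(s/\ep,x_2/\ep)$, smooth in $(s^2,x_2)$ away from the $q_i$, with these
properties. It is odd in $x_2$ and invariant under $x_2\mapsto10\ep-x_2$. It
vanishes for $s\ge4\ep$, equals $1$ for $s=0$ and $0<x_2<10\ep$, and equals
$b_0x_2/r$ within distance $2\ep$ of $q_0$. Let $e_F$ be obtained from $e_+$ by
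replacing $d\tau$ with
\[
d\tau+\frac\beta\pi F\,d\vartheta .
\]
Along the segments of $C_+$ between the $q_i$ we extend the circle bundle using
$\tau\pm\beta\vartheta/\pi$ as fibre coordinate. Then $e_F$ is smooth and
$\widehat G$ still acts isometrically. We obtain a circle bundle $N$ over
$S^3\setminus(\Gamma\cup\{q_i\})$, of degree $\pm4$ around each $q_i$, on which
$D$ acts freely.

Near $q_0$, the bundle $N$ with its connection and the involution $\iota$ is the
model for the end of $\AH$. Scale $\AH$ so that its fibres have limiting length
$b_0\beta$. Then $g_{\AH}=e_F+O(m/r)$ with derivatives. The rotation
$\pa_\vartheta$ belongs to the $SO(3)$ action, because a rotation of $\RR^3$ has
only one infinitesimal lift which preserves the connection and commutes with the
involution. In $N/D$ we insert $\AH$ at $q_0$, and by means of $\kappa$ at
$q_1$, and set
\[
g=e_F+\chi(r/\ep)(g_{\AH}-e_F)+\big(1-\chi(s/4\ep)\big)(g_0-e_+)
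\]
on the \emph{tube} $s\le8\ep$. Elsewhere put $g=g_0$.

This defines a closed Riemannian manifold $(M,g)$, obtained from $N/D$ by
inserting $n$ copies of $S$ and two copies of $\AH$. The group $G=\widehat G/D$
acts on it isometrically. \emph{Invariant} will mean $G$-invariant. Away from
the two copies of $\AH$ we regard tensors on $M$ as $D$-invariant tensors on the
cover.

\begin{lemma}\label{top}
The manifold $M$ is homeomorphic to $\#_n(S^2\times S^2)$.
\end{lemma}

\begin{proof}
The base of $N$ is simply connected, so $\pi_1(N/D)$ is an extension of $D$ by
the group generated by the fibre. Inserting $S$ kills the fibre. Since the fibre
generates $\pi_1(\AH)$, inserting the two copies of $\AH$ then kills $\iota$ and
$\gamma\iota$, which generate $D$. So $M$ is simply connected. Its Euler
characteristic is $2n+2$. Its signature is zero, because $\kappa$ reverses the
orientation.

The Euler class of $N$ is even, so $N$ has exactly one spin structure for which
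the fibres bound. It extends over the copies of $S$. Exactly one of the two spin
structures of $\AH$ has bounding fibre. It determines lifts of $\iota$ and
$\gamma\iota$ to involutions of the spin bundle of $N$, and their product is a
lift $\tilde\gamma$ of $\gamma$. Near $C_-$ the map $\gamma$ belongs to a circle
action which turns once in the normal disc and once in $\tau$. Each of these
turns acts on spinors by $-1$. As $n/2$ is even, $\tilde\gamma^{n/2}=1$ whatever
the sign of the lift. So $D$ lifts, and $M$ is spin. The result follows from
Freedman's classification \cite{Freedman}.
\end{proof}

Let $\rho$ be $m$ plus the distance in $S^3$ to $\Gamma\cup\{q_i\}$, extended so
as to be comparable to $m$ on the central parts of the inserted pieces. Let
$\mu$ be $n/\beta$ times the Riemannian measure of $M$. It corresponds to a
measure on $S^3$ comparable to the standard one, and all integrals over $M$ are
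taken with respect to it. Put $E=\Ric(g)-3g$.

\begin{lemma}\label{error}
For each $j$, $|\nabla^j\Rm|\lesssim(m\rho^{-3}+1)\rho^{-j}$ and
$|\nabla^jE|\lesssim\ep\rho^{-2-j}$. Moreover $\int|E|\lesssim\ep L$. On
$\cW\cap\{r\ge m\}$ the connection coefficients of the frame are
$O(m\rho^{-2}+1)$, and
\begin{equation}\label{curv}
\Ro=\sR[\pa^2\phi]+O(m^2\rho^{-4}+\ep^3\rho^{-3}+1).
\end{equation}
\end{lemma}

\begin{proof}
The statements about $\Rm$ and the frame are read off from the formulas for $g$.
We claim that $|\nabla^jE|\lesssim\ep^3\rho^{-3-j}$ on $\cW$.

For $r\le\ep$ we have $g=g_S+(1-\chi(r/2m))v$. The flat linearized Ricci tensor
of $v$ vanishes there, since $\phi-m/r$ is harmonic and the rest of $v$ is
linear. The cutoff and the difference between $g_S$ and $e$ contribute
$O(m\ep r^{-3})$, and the remaining terms are $O(1)$. For $r\ge\ep$ and
$|z|\le2\ep$, the same cancellation of the linear terms gives $E=O(1)$. For
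$|z|\ge2\ep$ the metric $g_0$ is Einstein, and
$E=O((1+|z|/\ep)e^{-c|z|/\ep})$. Each derivative costs a factor $\rho^{-1}$.
This proves the claim.

In the tube, $E=-3g$ for $r\le\ep$, and $\nabla^jE=O(\ep^{-1-j})$ for $r\ge\ep$.
Elsewhere $E=0$. The tube has measure $O(\ep^2)$ and
$\int_{\cW}\rho^{-3}\lesssim n^2L$, so the stated bounds follow.
\end{proof}

\section{Fibre estimates}\label{S4}

Write $\|h\|^2=\int|\nabla h|^2+|h|^2$, and let $\|\cdot\|_{-1}$ be the dual
norm. For $q\in M$ let $B_q$ be the ball of radius $c\rho(q)$ in $T_qM$, with
the metric pulled back by the exponential map; here $c$ is small and fixed. By
Lemma~\ref{error} these balls have uniformly bounded geometry when rescaled to
unit size. Let $|h|_{j,\sigma}$ be the supremum over $q$ of the scale-invariant
$C^{j,\sigma}$ norm of $h$ on $B_q$, with $\sigma\in(0,1)$ fixed.

The next lemma controls the non-constant modes on the fibres. The fibres
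are the $\tau$-circles at distances less than $\ep$ from the inserted pieces,
and the period cells of $\alpha$ and $\gamma$ further out. Let $s_+$ denote the
distance from $C_+$.

\begin{lemma}\label{hardy}
Let $h$ be an invariant tensor field.
\begin{enumerate}
\item There is a constant array $\bar h$ with
$|\bar h|^2+\int_{\cW}\rho^{-2}|h-\bar h|^2\lesssim\|h\|^2$.
\item We can write $|h|=f_0+f_1$ with
$f_0^2\lesssim(1+|\log(s_++\ep)|)\|h\|^2$ and
$\int\rho^{-2}f_1^2\lesssim\|h\|^2$.
\item The mean of $|h|^2$ over any $B_q$ is $O(\ep^{-1}\|h\|^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $f$ be a function invariant under $\alpha$ and $\gamma$. Its
oscillation along the $\tau$-circles is controlled by the Poincar\'e inequality,
with constant $O(m)$. On the part of an inserted piece where $\rho\lesssim m$ we
use instead the Poincar\'e inequality of a fixed compact domain. To the fibre
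average we apply Hardy's inequality in three dimensions on a period cell of the
layer $|z|\le5\ep$. This gives
$\int\rho^{-2}|f-\bar f|^2\lesssim\int|\nabla f|^2$ on the layer, where $\bar f$
is the mean of $f$ over the part of the layer where $r\ge\ep$.

For $|z|\ge5\ep$ let $f^\flat(z)$ be the mean over the level set. The Poincar\'e
inequality on period cells gives
$\int|f-f^\flat|^2\lesssim\ep^2\int|\nabla f|^2$. The one-dimensional Hardy
inequality, with the trace inequality on the layer, gives
$\int z^{-2}|f^\flat-\bar f|^2\lesssim\int|\nabla f|^2$. This proves (1) for
functions.

Apply this to $|h|$. Since $m\rho^{-2}$ is bounded in $L^2$, we get
$\int_{\cW}m^2\rho^{-4}|h|^2\lesssim\|h\|^2$. By Lemma~\ref{error} the frame
components of $h$ therefore have gradients of $L^2$ norm $O(\|h\|)$ on
$r\ge m$, and the same argument applies to them there. The region $r\le m$ is
covered by the bound just obtained. This proves (1), and also (2) on $\cW$.

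Near $C_+$ argue in the same way for $f=|h|$. Take $f_0$ to be the mean over the
tube for $s\le8\ep$, and the mean over the level set of $s$ for $s\ge8\ep$. The
bound on $f_0$ is the logarithmic bound for radial functions in two dimensions.
Where $\rho$ is bounded below take $f_0=0$. This proves (2).

Finally, the $G$-orbit of the image of $B_q$ has measure at least a multiple of
$\ep\rho(q)^2$. The worst case is $\rho\sim m$ in the tube, where the measure is
of order $nm^3$. As $|h|$ is invariant, (3) follows from (2).
\end{proof}

Part (2) shows that for any function $F\ge0$ and any invariant $h$,
\begin{equation}\label{mult}
\int F|h|^2\lesssim\Big(L\int F+\sup\rho^2F\Big)\|h\|^2 .
\end{equation}

\begin{lemma}\label{limits}
Suppose that $n\to\infty$ and that $h_n$ are invariant tensors with
$\|h_n\|\le1$. Along a subsequence, $\bar h_n\to H$ and the following limits
exist, weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$.
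\begin{enumerate}
\item On the open caps, away from $C_+$, the $\tau$-averages of $h_n$ converge
to a homogeneous tensor $h_\infty$ of finite energy. Its components tend to $H$
as $z\to0\pm$, and $\int_M|h_n|^2\to\int|h_\infty|^2$.
\item On the copy of $S$ at $p_0$, rescaled to $m=1$, the components of $h_n$
converge to those of a $\kappa$-invariant tensor $h_S$ with
$\int|\nabla h_S|^2+r^{-2}|h_S-H|^2<\infty$.
\item On $\AH$, rescaled in the same way, the components of $\ep^{1/2}h_n$
converge to those of a tensor $h_{\AH}$ with
$\int|\nabla h_{\AH}|^2+(1+r)^{-2}|h_{\AH}|^2<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the oscillation in $\tau$ tends to zero in $L^2$, and the translations
generated by $\alpha$ and $\gamma$ become dense. The sign changes come from
$\iota$ and $\kappa$. Lemma~\ref{hardy} gives
$\int_{\cW}z^{-2}|h_\infty-H|^2<\infty$, and it shows that no $L^2$ mass
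concentrates at the wall or at $C_+$.

Under rescaling, the energy of an invariant tensor on the copies of $S$ is a
fixed multiple of $n^2m\sim1$ times the energy on one unit copy. For $\AH$ the
factor is $nm\sim\ep$. So (2) and (3) follow from Lemma~\ref{hardy} and
Rellich's theorem. In (3) note that $\ep f_0^2=O(\ep L)$ tends to zero.
\end{proof}

\section{Invertibility}\label{S5}

The only null vector of the models which survives the symmetry is
$\nabla^2\zeta_3$ on $S$. It corresponds to moving the lattice off the wall. Let
$\Theta$ be the invariant tensor which equals
$m^{-1}\chi(r/m)\nabla^2\zeta_3$ on each copy of $S$ and vanishes elsewhere. By
Lemma~\ref{hardy}(1), $\|\Theta\|_{-1}\lesssim1$. For invariant $h$ and real
$c_1,c_2$ set
\[
\mathcal P(h,c_1,c_2)=\Big(Ph-c_1\Lie_Zg-c_2\Theta,\ \int\langle
h,\Theta\rangle,\ \int\langle Bh+c_1Z,Z\rangle\Big).
\]

\begin{prop}\label{invert}
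For large $n$, if $\mathcal P(h,c_1,c_2)=(f,d_1,d_2)$ then
\[
\|h\|+|c_1|+|c_2|\lesssim\|f\|_{-1}+|d_1|+|d_2| .
\]
\end{prop}

\begin{proof}
Otherwise there is a sequence with $n\to\infty$ along which the left side equals
$1$ and the right side tends to zero. Pass to the limits of Lemma~\ref{limits},
and let $c_1$ and $c_2$ converge as well.

\emph{The model equations.} Test the equation against tensors of bounded norm
which are compactly supported in one of the three models. This gives
\[
Ph_\infty=c_1\Lie_Zg_0,\qquad Ph_S=c_2\chi(r)\nabla^2\zeta_3,\qquad
Ph_{\AH}=0 .
\]
The first equation holds across $C_+$, which has codimension two and so has
capacity zero. Hence $h_\infty$ is smooth on each closed cap. The two scalar
conditions also pass to the limit. By Lemma~\ref{ah}, $h_{\AH}=0$. Pair the
second equation with $\chi(r/R)\nabla^2\zeta_3$. The left side is $O(R^{-1})$,
so $c_2=0$ in the limit. Thus Lemma~\ref{schw} applies to $h_S$.

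\emph{The transmission conditions.} Let $K$ be a constant array with the five
homogeneous components. Take a homogeneous tensor supported in $\cW$ whose
components equal $K$ near the wall. Let $k$ be the tensor on $M$ whose frame
components are those of this tensor multiplied by $1-\chi(r/m)$. It is
invariant and $\|k\|\lesssim1$. So
\[
\int\langle\nabla h,\nabla k\rangle-2\langle\Ro h,k\rangle\longrightarrow0 .
\]
Fix $R$ large and $\delta$ small, and split the integral into three parts.

The part over $r\le Rm$ converges to $n^2m$ times the corresponding integral for
$h_S$, taken per unit of $\tau$. Integration by parts turns this into the
integral of $\langle\nabla_\nu h_S,K\rangle$ over $r=R$. The spherical mean of
$r\pa^2r$ is $\frac23I$, and $4\pi mn^2=2t\ell^2$. So by \eqref{expansion} the
limit is
\[
-2t\ell^2\big\langle C(H)-\tfrac23\sR[I]H,K\big\rangle+O(R^{-1/2}).
\]

On $\Omega=\{r\ge Rm,\ |z|\le\delta\}$ the $L^2$ norm of $m\rho^{-2}+1$ is
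$O(R^{-1/2}+\delta^{1/2})+o(1)$. This bounds the gradient term. By
Lemma~\ref{hardy}(1) it also bounds the error made in replacing $h$ by $\bar h$
in the curvature term. By \eqref{curv} we may then replace $\Ro$ by
$\sR[\pa^2\phi]$, and $\mu$ by Euclidean measure, with an error of the same
size. The divergence theorem gives
\begin{equation}\label{mean}
\int_\Omega\pa^2\phi\,dx=2t\ell^2\big(\tfrac13I-dz^2\big)+o(1).
\end{equation}
The first term comes from the spheres $r=Rm$ and the second from $|z|=\delta$.
So, up to the errors indicated, this part is
$-4t\ell^2\langle\sR[\frac13I-dz^2]H,K\rangle$.

The part over $|z|\ge\delta$ converges to
$-\ell^2\langle[h_\infty'],K\rangle+O(\delta)$, by the equation on the caps.

Add the three parts and let $R\to\infty$ and $\delta\to0$. The terms in $\sR[I]$
cancel, and we obtain
\[
[h_\infty']=4t\,\sR[dz^2]H-2t\,C(H).
\]
Written out in components, this is \eqref{jump}.

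\emph{Conclusion.} Proposition~\ref{macro} now gives $h_\infty=0$ and $c_1=0$,
and hence $H=0$. By Lemma~\ref{schw} and $\kappa$-invariance, $h_S$ is a
multiple of $\nabla^2\zeta_3$. It is orthogonal to $\chi(r)\nabla^2\zeta_3$, so
it vanishes. Along the sequence, therefore, $\|Ph\|_{-1}\to0$ and
$\int|h|^2\to0$. We shall have the contradiction $\|h\|\to0$ once we show that
$\int\langle\Ro h,h\rangle\to0$.

Where the curvature is bounded this is clear. On the regions $r\le Rm$ it
follows from the strong local convergence to $h_S=0$ and $h_{\AH}=0$. On the
rest of a neighbourhood of $C_+$, Lemma~\ref{hardy}(2) gives
$\int m\rho^{-3}|h|^2\lesssim R^{-1}+\ep L^2$. On $\Omega$ we may replace $h$ by
$\bar h$ as before, with an error $O(R^{-1/2}+\delta^{1/2})+o(1)$. The integral
of $\Ro$ over $\Omega$ is bounded, by \eqref{curv} and \eqref{mean}, and
$\bar h\to0$. Letting $R\to\infty$ and $\delta\to0$ completes the proof.
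\end{proof}

On the domain and range of $\mathcal P$ we use the norms
\[
\|h\|+\ep^{1/2}|h|_{2,\sigma}+|c_1|+|c_2|,\qquad
\|f\|_{-1}+\ep^{1/2}|\rho^2f|_{0,\sigma}+|d_1|+|d_2| .
\]
Schauder estimates on the balls $B_q$, with Lemma~\ref{hardy}(3), give
\[
|h|_{2,\sigma}\lesssim|\rho^2Ph|_{0,\sigma}+\ep^{-1/2}\|h\| .
\]
The operator $P$ is elliptic and self-adjoint and commutes with $G$, so
$\mathcal P$ has index zero. By Proposition~\ref{invert} it is invertible, and
its inverse is bounded in these norms uniformly in $n$.

\section{The Einstein equation}\label{S6}

For $\tilde g=g+h$ let
$V^k=\tilde g^{ij}(\tilde\Gamma^k_{ij}-\Gamma^k_{ij})$ be DeTurck's vector field
\cite{DeTurck}. Its linearization is $Bh$. Put $W=V+c_1Z$. We first solve
\begin{equation}\label{gauged}
2\Ric(\tilde g)-6\tilde g-\Lie_W\tilde g=c_2\Theta,\qquad
\int\langle h,\Theta\rangle=0,\qquad\int\langle W,Z\rangle=0 .
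\end{equation}

\begin{prop}\label{solve}
For large $n$ the system \eqref{gauged} has a smooth invariant solution with
$\|h\|+\ep^{1/2}|h|_{2,\sigma}+|c_1|+|c_2|\lesssim\ep L^2$.
\end{prop}

\begin{proof}
By the standard formula for the Ricci--DeTurck operator \cite{Shi},
\[
2\Ric(\tilde g)-6\tilde g-\Lie_V\tilde g=2E+Ph+E*h+Q(h),
\]
where
\[
Q(h)=\nabla\big(a_1(h)*\nabla h\big)+a_0(h)*\nabla h*\nabla h+a_2(h)*\Rm .
\]
Here $*$ denotes a contraction, and $a_j$ is a universal smooth function which
vanishes to order $j$ at $h=0$.

Lemma~\ref{error} and \eqref{mult} give $\int|E||k|^2\lesssim\ep L^2\|k\|^2$. By
the Cauchy--Schwarz inequality, $\|E\|_{-1}\lesssim\ep L^{3/2}$. So the term $2E$
has norm $O(\ep L^2)$ in the range of $\mathcal P$, and $h\mapsto E*h$ has
operator norm $O(\ep L^2)$.

Again by \eqref{mult},
\[
\int|\Rm||k|^2\lesssim L^2\|k\|^2,\qquad
\int|\nabla h|^2|k|^2\lesssim\big(L\|h\|^2+|h|_{2,\sigma}^2\big)\|k\|^2 .
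\]
For small $|h|_{2,\sigma}$ it follows that
\[
\|Q(h)\|_{-1}\lesssim L^2\|h\|\big(\|h\|+|h|_{2,\sigma}\big),\qquad
|\rho^2Q(h)|_{0,\sigma}\lesssim|h|_{2,\sigma}^2,
\]
and the corresponding bounds hold for differences. Thus on the ball of radius
$\ep^{3/4}$ in the domain of $\mathcal P$, the map $Q$ has Lipschitz constant
$O(\ep^{1/4}L^2)$. The same is true of the remaining non-linear terms,
$c_1\Lie_Zh$ and $\int\langle V-Bh,Z\rangle$. The contraction principle gives
the solution, and elliptic regularity shows that it is smooth.
\end{proof}

\begin{prop}\label{einstein}
For large $n$ this solution has $W=0$ and $c_2=0$. Hence
$\Ric(\tilde g)=3\tilde g$.
\end{prop}

\begin{proof}
The Bianchi identity for $\tilde g$ gives
$\tilde\Delta W+\widetilde{\Ric}(W)=-c_2\tilde B\Theta$. Suppose that
$(W,c_2)\ne0$ for a sequence $n\to\infty$. Divide $(W,c_2/m)$ by
$\|W\|+|c_2|/m$ to obtain a pair $(\hat W,\hat c)$ with $\|\hat W\|+|\hat c|=1$.
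We claim that for invariant vector fields $Y$,
\begin{equation}\label{weak}
\int\langle\nabla\hat W,\nabla Y\rangle-3\langle\hat W,Y\rangle
=-\hat c\int\langle m\Theta,\nabla Y\rangle+o(1)\|Y\| .
\end{equation}
Indeed, by Proposition~\ref{solve} and \eqref{mult}, multiplication by
$|\nabla h|$ or by $|W|$ has norm $o(1)$ from invariant $H^1$ to $L^2$. This
accounts for the change from $\tilde g$ to $g$. In
$\widetilde{\Ric}=3\tilde g+\frac12\Lie_W\tilde g+\frac12c_2\Theta$ it also
accounts for the second term, because
$(\Lie_W\tilde g)(\hat W,Y)=(\Lie_{\hat W}\tilde g)(W,Y)$. The third term
contributes $O(|c_2|)\|Y\|$ by Lemma~\ref{hardy}(1). Finally $\Theta$ is
trace-free for $g$, and $m\Theta$ is bounded in $L^2$. This proves \eqref{weak}.

Apply Lemma~\ref{limits} to $\hat W$. The limit on the caps satisfies the
hypotheses of Lemma~\ref{vector}, so it vanishes. Thus $\int|\hat W|^2\to0$, and
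the limit $W_S$ on $S$ has $\int|\nabla W_S|^2+r^{-2}|W_S|^2<\infty$.

Now take for $Y$ the field $e_z$, cut off inside $\cW$, plus
$\chi(r/\ep)(\nabla\zeta_3-e_z)$ on each copy of $S$, with the gradient taken
for $g_S$. Then $|\nabla Y|\lesssim m\rho^{-2}+1$. Splitting the integral as in
\S\ref{S5}, we see that the left side of \eqref{weak} tends to a constant
multiple of $\int_S\langle\nabla W_S,\nabla^2\zeta_3\rangle$. This is zero, since
$\nabla^2\zeta_3$ is square integrable and divergence-free. On the right,
$\int\langle m\Theta,\nabla Y\rangle$ is a fixed positive number. Hence
$\hat c\to0$. Taking $Y=\hat W$ in \eqref{weak} now gives $\|\hat W\|\to0$,
which contradicts the normalization.
\end{proof}

\section{Killing fields\label{S7}}

\begin{prop}\label{killing}
For large $n$ the metric $\tilde g$ has no non-zero Killing field.
\end{prop}

\begin{proof}
Suppose that $X_n\ne0$ is a Killing field for a sequence $n\to\infty$. Since
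$|h|_{2,\sigma}\to0$, the curvatures of $\tilde g$ and $g$ differ by
$o(\rho^{-2})$. So $|\Rm(\tilde g)|\ge cm^{-2}$ on the bolts, and this inequality
can hold only where $\rho\lesssim m$. The flow of $X_n$ preserves
$|\Rm(\tilde g)|$. It therefore keeps a point $p$ of the bolt at $p_0$ within
distance $O(m)$ of its initial position, for all time.

Fix a small $\delta>0$. The universal cover of the region $\delta/2<z<2\delta$
of $M$ is an interval times $\RR^3$, and on it $\tilde g\to g_0$ in $C^2$.
Normalize the one-jet of $X_n$ at a fixed point of this cover. Along curves, the
one-jet of a Killing field satisfies a linear differential equation whose
coefficients involve only the connection and the curvature. So a subsequence
converges locally in $C^1$ to a non-zero Killing field $X$ of $g_0$.

The norm of the Weyl tensor of $g_0$ is a constant times $b^{-3}$, so $X$ is
tangent to the flat level sets of $z$. The fields $X_n$ are invariant under
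$\gamma$, under $\iota$ and under $\tau\mapsto\tau+\beta$. Hence $X$ is
invariant under all translations in $(x_2,\tau)$ and under $\iota$. On each level
set it is therefore a periodic affine field, and so is constant. Killing's
equation shows that it does not depend on $z$. As $\iota$ reverses $\pa_{x_2}$
and $\pa_\tau$, we may assume after scaling that $X=\pa_{x_1}$.

Let $q$ be a point with $z=\delta$ and $(x_1,x_2)=(0,5\ep)$. Its distance from
$p$ is at most $2\delta$ for large $n$. The flow of $X_n$ for time $\ell/4$ takes
$q$ to a point with $x_1=\ell/4+o(1)$. On $\cW/D$ the coordinate $x_1$ is
defined modulo $\ell/2$. So the new point has distance at least $c'$ from $p$,
where $c'>0$ depends on neither $\delta$ nor $n$. But the flow is isometric and
moves $p$ by only $O(m)$. If $2\delta<c'$ this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Lemma~\ref{top} gives the topology, and Propositions~\ref{solve}
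and~\ref{einstein} give the Einstein metric. Its volume is comparable to
$\beta/n$, and so to $n^{-3}$. Einstein metrics are real analytic \cite{Besse},
and $M$ is simply connected. By Nomizu's theorem \cite{Nomizu}, a Killing field
on a connected open set therefore extends to $M$, and it vanishes by
Proposition~\ref{killing}.

If the holonomy group were a proper subgroup of $SO(4)$, then $\tilde g$ would
either have a parallel vector field or be K\"ahler for one of the two
orientations \cite{Besse}. The first is impossible because $\Ric>0$. In the
second case $M$ would be a del Pezzo surface and $b_2(M)\le9$, whereas
$b_2(M)=2n$.
\end{proof}

\end{document}
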